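\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[colorlinks, citecolor=blue, linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dett}{\operatorname{det}_2}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
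\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Singular solutions on convex domains]{Singular solutions of elliptic Dirichlet problems on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for elliptic operators of order $2m$ with real constant coefficients on bounded convex domains in $\R^d$. For smooth data, the derivatives of order $m$ of the solution are known to be bounded if $d=2$, and in every dimension for the Laplacian and the Bi-Laplacian. We show that this is false in general. For all $d\ge3$ and $m\ge2$ we give an explicit family of operators for which it fails at the vertex of a convex circular cone, and we do the same for second-order systems. For the polyharmonic operator $(-\Delta)^m$ with $m\ge4$, we construct convex domains in all sufficiently large dimensions on which the solution itself is unbounded.
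\end{abstract}

\maketitle

\section{Introduction}

Convexity is the classical substitute for smoothness in elliptic regularity theory. On a bounded convex domain, a solution of the Poisson equation with zero boundary values and smooth right-hand side belongs to $H^2$ (see \cite[Chapter~3]{Gri85}). Comparison with barriers on supporting half-spaces shows that its gradient is bounded. For equations of higher order and for systems there is no comparison principle, and it is an old question whether convexity still forces the derivatives that appear in the energy to be bounded.

Two positive results are known. Kozlov and Maz'ya \cite{KM01} proved that the derivatives of order $m$ are bounded on every \emph{plane} convex domain, for every elliptic equation of order $2m$ with real constant coefficients. Maz'ya \cite[Problem~7]{Maz02} then asked about the Bi-Laplacian in higher dimensions, and Mayboroda and Maz'ya \cite{MM08} proved that its solutions have a bounded Hessian on convex domains of \emph{every} dimension. For general operators in dimension $d\ge3$, and in particular for the higher powers of the Laplacian, the question has to our knowledge remained open. We refer to \cite{BM16} and \cite{Maz18} for background.

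Without convexity, solutions can be unbounded. Maz'ya and Nazarov \cite{MN86} found this for an anisotropic fourth-order operator in the exterior of a thin cone in dimension $d\ge8$. Recently, Li \cite{Li26} obtained unbounded solutions for the polyharmonic operator on general domains, in answer to questions of Maz'ya on the Wiener test. We know of no earlier example of this kind on a convex domain.

In this paper we answer the question for convex domains in the negative. We consider the problem
\begin{equation}\label{dir}
Lu=f\ \text{ in }\Omega,\qquad u\in H^m_0(\Omega),
\end{equation}
where $f\in C_c^\infty(\Omega)$, in the following setting. Here $B_r$ is the open ball of radius $r$ about the origin.

\begin{hyp}\label{hyp}
The set $K\subsetneq\R^d$ is a non-empty open convex cone with vertex $0$, and $\Omega$ is a bounded convex domain with $\Omega\cap B_1=K\cap B_1$. The operator
\[
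L=(-1)^m\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}\,\partial^{\alpha+\beta}
\]
has real constant coefficients $a_{\alpha\beta}=a_{\beta\alpha}^\top$, which are numbers or, for a system, square matrices. Its symbol $L(\xi)=\sum a_{\alpha\beta}\xi^{\alpha+\beta}$ is positive definite for $\xi\in\R^d\setminus\{0\}$.
\end{hyp}

Our first construction resembles the treatment of the Bi-Laplacian on Lipschitz domains by Denk, Kunze and Plo\ss\ \cite{DKP21}. They define the operator by a form with principal part $\int\alpha\Delta u\,\overline{\Delta v}$ and regard $u$ and $\alpha\Delta u$ as solutions of two second-order problems, linked by Green's formula. In this way the regularity of the Laplacian passes to the fourth-order operator. We use a similar splitting to pass on singularities. The form $\int|Pu|^2$ is non-negative whether or not $P$ is elliptic, and we take for $P$ the wave operator. On a cone inside the light cone, the homogeneous solutions of $P^2u=0$ split into solutions of two second-order equations on a hyperbolic ball, coupled only through their Cauchy data. As in \cite[Section~7]{DKP21}, the counterexample is then carried over from a degenerate limiting form to nearby admissible ones.

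In Section~\ref{s.green} we use Green's formula to turn a homogeneous solution in $K$ into a lower bound for a solution of \eqref{dir}, see Proposition~\ref{p.green}.

Section~\ref{s.wave} contains our first main result, Theorem~\ref{t.wave}. For all $d\ge3$ and $m\ge2$, the derivatives of order $m$ need not be bounded on a convex domain, and they need not belong to $L^p$ if $p>2d/(d-2)$. For $d\ge2m+3$, the solution itself can be unbounded. For $m=2$ the operator is
\[
(\partial_d^2-\partial_1^2-\dots-\partial_{d-1}^2)^2+\eps\Delta^2 .
\]
Thus the theorem of Kozlov and Maz'ya does not extend to any higher dimension. The same conclusions hold with $m=1$ for a symmetric second-order system.

The remaining sections concern $(-\Delta)^m$, for which only the domain is at our disposal. In Section~\ref{s.interval} we split the equation $(-\partial^2-z)^mu=0$ on an interval into two equations of order $m$. We show that for $m\ge4$ it has a Dirichlet eigenvalue with $\re z<0$ (Proposition~\ref{p.left}). In Section~\ref{s.thin} we introduce thin convex cones in high dimensions and describe their eigenvalue asymptotics in terms of the interval.

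In Section~\ref{s.poly} we combine these facts to prove our second main result, Theorem~\ref{t.poly}. For every $m\ge4$ and all large $d$, there is a convex domain on which a solution of \eqref{dir} with $L=(-\Delta)^m$ is unbounded. So the theorem of Mayboroda and Maz'ya does not extend to these powers of the Laplacian. Our method does not decide the case of $(-\Delta)^3$, see Remark~\ref{r.open}.

\section{Homogeneous solutions and Green's formula on convex cones}\label{s.green}

We write
\[
\fa(u,v)\coloneqq\sum_{|\alpha|=|\beta|=m}\int a_{\alpha\beta}\,\partial^\beta u\cdot\overline{\partial^\alpha v}\dx x
\]
for the form of $L$. By Plancherel's theorem it is coercive on $H_0^m(\Omega)$, so that \eqref{dir} is uniquely solvable. Elements of $H_0^m$ are always extended by zero. The letters $c$ and $C$ denote positive constants that may change from line to line.

Every $v\in H_0^m(\Omega)$ vanishes on one half of $B_r$. Poincar\'e's inequality therefore gives
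\begin{equation}\label{poinc}
\|\nabla^jv\|_{L^2(B_r)}\le Cr\,\|\nabla^{j+1}v\|_{L^2(B_r)},\qquad 0\le j<m.
\end{equation}
If in addition $Lv=0$ in $\Omega\cap B_{2r}$, we have Caccioppoli's inequality
\begin{equation}\label{cacc}
\|\nabla^mv\|_{L^2(B_r)}\le Cr^{-m}\|v\|_{L^2(B_{2r})},
\end{equation}
see, e.g., \cite[Section~3]{Bar16}. In the following definition, $L$ need not be elliptic.

\begin{definition}
A number $\sigma\in\CC$ is an \emph{exponent} of $L$ in $K$ if there is a function $U\ne0$, positively homogeneous of degree $m-\frac d2+\sigma$, such that $LU=0$ in $K$ and $\zeta U\in H_0^m(K)$ for all $\zeta\in C_c^\infty(\R^d\setminus\{0\})$.
\end{definition}

If $\re\sigma\le0$, then $U$ has infinite energy near the vertex. Pairing with such solutions is a standard tool in the theory of conical points, see \cite{KMR01}. We need the following version.

\begin{proposition}\label{p.green}
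Assume Hypothesis~\ref{hyp}, and let $\sigma$ be an exponent with $s\coloneqq-\re\sigma\ge0$. Then there is a real $f\in C_c^\infty(\Omega)$ such that the solution of \eqref{dir} satisfies
\begin{equation}\label{lower}
\|\nabla^ju\|_{L^2(B_r)}\ge c\,r^{m-j+s}
\end{equation}
for $0\le j\le m$ and all small $r>0$. In particular, $\nabla^ju\notin L^p(\Omega)$ whenever $2<p\le\infty$ and $m-j+s<\frac d2-\frac dp$.
\end{proposition}

\begin{proof}
Fix a real $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. Put $\chi_r\coloneqq\chi(\cdot/r)$ and
\[
[v]_r\coloneqq\sum_{j=0}^mr^{j-m}\|\nabla^jv\|_{L^2(B_r\setminus B_{r/2})}.
\]
The integrands of $\fa(v,\chi_rw)$ and $\fa(\chi_rv,w)$ agree outside $B_r\setminus B_{r/2}$. We denote the integral of their difference by $\fc_r(v,w)$. By the Leibniz rule, $|\fc_r(v,w)|\le C[v]_r[w]_r$.

Let $U$ belong to $\sigma$. For $\psi\in C_c^\infty(\Omega)$ we have $\fa(U,\chi\psi)=0$, so $\fa(\chi U,\psi)=-\fc_1(U,\psi)$. This is a bounded functional of $\psi\in H_0^m(\Omega)$. Hence there is $v\in H_0^m(\Omega)$ such that $Z\coloneqq\chi U-v$ solves $LZ=0$ in $\Omega$. By homogeneity $[U]_r=r^{-s}[U]_1$, while $[v]_r\to0$ as $r\to0$ by \eqref{poinc}. Thus $Z\ne0$, and $[Z]_r\le Cr^{-s}$ for small $r$.

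Choose a real $f\in C_c^\infty(\Omega)$ with $\la f,Z\ra\ne0$, and let $r$ be so small that $f=0$ on $B_{2r}$. Since $(1-\chi_r)Z\in H_0^m(\Omega)$, we have $\la f,Z\ra=\fa(u,(1-\chi_r)Z)$. Since $(1-\chi_r)u$ is a limit of test functions that vanish on $B_{r/2}$, we have $\fa((1-\chi_r)u,Z)=0$. Subtracting, we obtain Green's formula
\[
\la f,Z\ra=-\fc_r(u,Z).
\]
It follows that $[u]_r\ge cr^s$, and \eqref{poinc} gives \eqref{lower} for $j=m$. Now \eqref{cacc} gives it for $j=0$, and \eqref{poinc} for the remaining $j$. The last assertion follows from H\"older's inequality.
\end{proof}

\section{Squares of the wave operator}\label{s.wave}

We begin with the second-order problem. Let $N\ge2$ and $\rho\coloneqq(N-1)/2$. We write points of $\R^N\times\R$ as $(x',t)$, mark operators in $x'$ by a prime, and put $\Box\coloneqq\partial_t^2-\Delta'$. In the light cone $\{|x'|<t\}$ we use the coordinates $t=q\cosh\theta$, $|x'|=q\sinh\theta$. Then
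\begin{equation}\label{hyperb}
\Box\big(q^{\nu-\rho}g(\theta)\big)=q^{\nu-\rho-2}(\nu^2-S)g,\qquad
S\coloneqq\partial_\theta^2+2\rho\coth\theta\,\partial_\theta+\rho^2 .
\end{equation}
In terms of $Y\coloneqq|x'|^2/t^2=\tanh^2\theta$, we have
\[
\Delta'\big(t^\lambda F(Y)\big)=t^{\lambda-2}D_NF,\qquad
\Box\big(t^\lambda F(Y)\big)=t^{\lambda-2}E_{N,\lambda}F,
\]
where
\[
D_N\coloneqq4Y\partial_Y^2+2N\partial_Y,\qquad
E_{N,\lambda}\coloneqq(\lambda-1-2Y\partial_Y)(\lambda-2Y\partial_Y)-D_N .
\]
Note that
\begin{equation}\label{shift}
\partial_YE_{N,\lambda}=E_{N+2,\lambda-2}\,\partial_Y .
\end{equation}
The equation $E_{N,\lambda}F=0$ is hypergeometric. Its solutions that are analytic at $0$ form a one-dimensional space. Consequently, the even analytic solutions of $Sg=\nu^2g$ are the multiples of
\[
g_\nu(\theta)\coloneqq(\cosh\theta)^{\nu-\rho}\,{}_2F_1\Big(\frac{\rho-\nu}2,\frac{\rho-\nu+1}2;\rho+\frac12;\tanh^2\theta\Big),
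\]
which is entire in $\nu$.

\begin{lemma}\label{l.asym}
There are numbers $c_\pm\ne0$ with the following property. Let $R\to\infty$ through the multiples of $2\pi$, and let $\nu=i+\omega/R$. Then, locally uniformly in $\omega\in\CC$,
\begin{align*}
e^{\rho R}g_\nu(R)&\to c_+e^\omega+c_-e^{-\omega},\\
e^{\rho R}g_\nu'(R)&\to(i-\rho)c_+e^\omega-(i+\rho)c_-e^{-\omega},\\
g_{\nu-k}'(R)/g_{\nu-k}(R)&\to k-i-\rho\qquad(k=1,2).
\end{align*}
\end{lemma}

\begin{proof}
For $\nu\notin\R$, Gauss's connection formula \cite[15.3.6]{AS64} reads $g_\nu=c(\nu)G_\nu+c(-\nu)G_{-\nu}$, where
\begin{align*}
c(\nu)&=\frac{2^{\rho-\nu}\,\Gamma(\rho+\frac12)\Gamma(\nu)}{\Gamma(\frac{\rho+\nu}2)\Gamma(\frac{\rho+\nu+1}2)}\ne0,\\
G_\nu(\theta)&=(2\cosh\theta)^{\nu-\rho}\,{}_2F_1\Big(\frac{\rho-\nu}2,\frac{\rho-\nu+1}2;1-\nu;\cosh^{-2}\theta\Big).
\end{align*}
As $\theta\to\infty$, we have $e^{(\rho-\nu)\theta}G_\nu\to1$ and $e^{(\rho-\nu)\theta}G_\nu'\to\nu-\rho$, locally uniformly in $\nu\notin\R$. Since $e^{\nu R}=e^\omega$, the first two limits hold with $c_\pm=c(\pm i)$. In $g_{\nu-k}$ the term with $G_{k-\nu}$ dominates, which gives the third.
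\end{proof}

Now let $d\ge3$ and write $x=(x',t)\in\R^{d-1}\times\R$. We consider the convex circular cones
\[
K_R\coloneqq\{(x',t):|x'|<t\tanh R\},\qquad R>0,
\]
and, for each $m\ge1$, one degenerate operator $L_0$. For $m\ge2$ it is the scalar operator
\[
L_0\coloneqq(-\Delta')^{m-2}\Box^2 .
\]
For $m=1$ it acts on vector fields $U=(v,p)$ with values in $\CC^{d-1}\times\CC$. Writing the wave equation as the first-order system $PU\coloneqq(\partial_tv-\nabla'p,\ \partial_tp-\dv'v)=0$, we put
\[
L_0U\coloneqq-P^2U+(\nabla'\dv'v-\Delta'v,\ 0).
\]
This is the operator of the form $\int|PU|^2+\sum_{j<k}|\partial_jv_k-\partial_kv_j|^2$. In both cases the symbol is non-negative, so
\begin{equation}\label{Leps}
L_\eps\coloneqq L_0+\eps(-\Delta)^m
\end{equation}
satisfies Hypothesis~\ref{hyp} for every $\eps>0$.

Put $\lambda\coloneqq m-\frac d2+\sigma$ and $B'\coloneqq\{y\in\R^{d-1}:|y|<\tanh R\}$. The identity
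\[
L_\eps\big(t^\lambda w(x'/t)\big)=t^{\lambda-2m}\big(\mathcal L_\eps(\sigma)w\big)(x'/t)
\]
defines a differential operator $\mathcal L_\eps(\sigma)$ whose coefficients are polynomials in $y$, $\sigma$ and $\eps$. The number $\sigma$ is an exponent in $K_R$ if and only if $\mathcal L_\eps(\sigma)$ has a non-trivial kernel in $H_0^m(B')$.

The principal symbol of $\mathcal L_\eps(\sigma)$ is $L_\eps(\eta,-y\cdot\eta)$. It is uniformly positive definite for $y\in B'$ and $|\eta|=1$ \emph{even if} $\eps=0$. Indeed, $L_0(\eta,\tau)$ equals $|\eta|^{2m-4}(\tau^2-|\eta|^2)^2$ for $m\ge2$ and has the eigenvalues $(\tau\pm|\eta|)^2$ and $\tau^2+|\eta|^2$ for $m=1$, whereas $|y\cdot\eta|\le|\eta|\tanh R$. By G\aa rding's inequality, $\mathcal L_\eps(\sigma)\colon H_0^m(B')\to H^{-m}(B')$ is therefore a Fredholm operator of index zero for all $\eps\ge0$. The elements of its kernel are analytic in $B'$ and smooth up to the boundary.

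The same holds on the subspaces of functions, or vector fields, that are invariant under the orthogonal transformations of $x'$. An exponent with an invariant solution $U$ will be called \emph{symmetric}.

\begin{proposition}\label{p.wave}
Let $d\ge3$, $m\ge1$ and $0<\delta<1$. For suitable $R$, the set of symmetric exponents of $L_0$ in $K_R$ has an isolated point $\sigma_0$ with $|\sigma_0+1-i|<\delta$.
\end{proposition}

\begin{proof}
We consider only non-real $\sigma$ and put $\nu\coloneqq\sigma+1$.\smallskip

(i) Let $m\ge2$. An invariant solution has the form $U=t^\lambda F(Y)$, where $F$ is analytic on $[0,b)$, $b\coloneqq\tanh^2R$, and
\[
D_{d-1}^{m-2}E_{d-1,\lambda-2}E_{d-1,\lambda}F=0,\qquad F(b)=\dots=F^{(m-1)}(b)=0.
\]
As $D_{d-1}Y^j=2j(2j+d-3)Y^{j-1}$, the operators $D_{d-1}^{m-2}$ and $\partial_Y^{m-2}$ have the same kernel among analytic functions. By \eqref{shift}, the problem is thus equivalent to
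\[
E_{N,\lambda'-2}E_{N,\lambda'}\tilde F=0,\qquad\tilde F(b)=\tilde F'(b)=0
\]
for $\tilde F\coloneqq F^{(m-2)}$, where $N\coloneqq d-1+2(m-2)$ and $\lambda'\coloneqq\lambda-2(m-2)=\nu-\rho$. Here $F$ is recovered by integrating from $b$. By \eqref{hyperb}, the even function $g(\theta)\coloneqq(\cosh\theta)^{\lambda'}\tilde F(\tanh^2\theta)$ has to solve
\[
\big(S-(\nu-2)^2\big)\big(S-\nu^2\big)g=0,\qquad g(R)=g'(R)=0.
\]

We split this into two second-order equations. The function $(S-\nu^2)g$ is a multiple of $g_{\nu-2}$, the function $(S-(\nu-2)^2)g$ is a multiple of $g_\nu$, and their difference is $-4\sigma g$. So the even analytic solutions of the equation are exactly the linear combinations of $g_\nu$ and $g_{\nu-2}$. These two functions are linearly independent. Hence $\sigma$ is a symmetric exponent if and only if
\[
W_R(\nu)\coloneqq g_\nu(R)g_{\nu-2}'(R)-g_\nu'(R)g_{\nu-2}(R)=0 .
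\]
In the limit of Lemma~\ref{l.asym},
\begin{equation}\label{lim1}
e^{\rho R}\,W_R(\nu)/g_{\nu-2}(R)\to(2-2i)c_+e^\omega+2c_-e^{-\omega}.
\end{equation}

(ii) Let $m=1$. We take $N=d-1$, so that $\lambda=\sigma-\rho$, and put $\Phi_\nu\coloneqq q^{\nu-\rho}g_\nu(\theta)$. For an invariant field $(v,p)$ the component $v$ is radial, so $\partial_jv_k=\partial_kv_j$. On such fields $L_0=-P^2$, and $PV=0$ means that $V=\nabla\Phi$ with $\Box\Phi=0$. If $V$ is homogeneous of non-real degree, then $\Phi$ can be chosen homogeneous.

Suppose that $P^2U=0$. Applying this to $V=PU$ gives $PU=c_2\nabla\Phi_{\nu-1}$. Since $P(tV)=V+tPV$, we can apply it again to $U-tPU$. So the invariant analytic solutions of degree $\lambda$ are exactly the fields
\[
U=c_1\nabla\Phi_\nu+c_2\,t\,\nabla\Phi_{\nu-1},
\]
and $U=0$ only if $c_1=c_2=0$. A non-zero solution that vanishes for $\theta=R$ exists if and only if the two gradients are linearly dependent there, that is, if and only if
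\[
W_R(\nu)\coloneqq(\nu-\rho)g_\nu(R)g_{\nu-1}'(R)-(\nu-1-\rho)g_\nu'(R)g_{\nu-1}(R)=0 .
\]
In the limit of Lemma~\ref{l.asym},
\begin{equation}\label{lim2}
e^{\rho R}\,W_R(\nu)/g_{\nu-1}(R)\to(2-2i)(i-\rho)c_+e^\omega-2\rho c_-e^{-\omega}.
\end{equation}

(iii) In \eqref{lim1} and \eqref{lim2} both coefficients are non-zero, so the limit has a zero and does not vanish identically. By Hurwitz's theorem, for large $R\in2\pi\mathbb N$ the function $W_R$ has an isolated zero $\nu=i+O(1/R)$.
\end{proof}

It remains to pass from $L_0$ to the elliptic operators \eqref{Leps}.

\begin{theorem}\label{t.wave}
Let $d\ge3$, $m\ge1$ and $0<\delta<1$. There are $R>0$ and $\eps>0$ with the following property. For $L=L_\eps$ and every bounded convex domain $\Omega$ with $\Omega\cap B_1=K_R\cap B_1$, there is a real $f\in C_c^\infty(\Omega)$ such that the solution of \eqref{dir} satisfies
\[
\|\nabla^ju\|_{L^2(B_r)}\ge c\,r^{m-j+1+\delta}
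\]
for $0\le j\le m$ and all small $r>0$.
\end{theorem}

\begin{proof}
Take $R$ and $\sigma_0$ from Proposition~\ref{p.wave}, and restrict $\mathcal L_\eps(\sigma)$ to the invariant subspaces. Let $D\subseteq\{|\sigma+1-i|<\delta\}$ be a closed disc about $\sigma_0$ that contains no other symmetric exponent of $L_0$. For small $\eps$, the inverses $\mathcal L_\eps(\sigma)^{-1}$ exist and are uniformly bounded on $\partial D$.

Suppose that they exist on all of $D$ for a sequence $\eps\to0$. By the maximum principle they are then uniformly bounded at $\sigma_0$. This makes $\mathcal L_0(\sigma_0)$ injective, a contradiction. So for all small $\eps>0$ the operator $L_\eps$ has an exponent in $D$, and Proposition~\ref{p.green} applies with $0<s<1+\delta$.
\end{proof}

Choosing $\delta$ small and using H\"older's inequality, we obtain

\begin{corollary}\label{c.wave}
Let $d\ge3$, $m\ge2$ and $p>2d/(d-2)$. There are a scalar elliptic operator of order $2m$ with real constant coefficients, a bounded convex domain $\Omega\subseteq\R^d$ and $f\in C_c^\infty(\Omega)$ such that the solution of \eqref{dir} has the following properties.
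\begin{enumerate}[(i)]
\item $\nabla^mu\notin L^p(\Omega)$. In particular, $\nabla^mu$ is unbounded.
\item If $d\ge5$, then $\nabla^{m-1}u$ is unbounded.
\item If $d\ge2m+3$, then $u$ is unbounded.
\end{enumerate}
The same holds with $m=1$ for a real symmetric system of $d$ equations that satisfies the Legendre condition.
\end{corollary}

\begin{remark}
Subtracting from $u$ a smooth solution of $Lw=f$ in $\R^d$ gives a solution of the homogeneous equation with smooth Dirichlet data. By (ii), the Agmon--Miranda maximum principle can therefore fail on convex domains for $d\ge5$.
\end{remark}

\section{An eigenvalue problem on an interval}\label{s.interval}

We now prepare the example for $(-\Delta)^m$. Let $\Zz$ be the set of all $z\in\CC$ for which
\begin{equation}\label{interval}
(-\partial_y^2-z)^mu=0,\qquad u\in H_0^m(-1,1),
\end{equation}
has a non-trivial solution. We describe $\Zz$ by a Hankel determinant. The same determinant is studied in \cite{CDHI22}, and the way we factorize it is familiar from random matrix theory.

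Put $k\coloneqq m-1$. Let $\ell_j\coloneqq(-1)^jL_j^{(-1)}$, where $L_j^{(\alpha)}$ are the Laguerre polynomials, and let $\ell_j\coloneqq0$ for $j<0$. Thus $\ell_0=1$ and $\ell_1(x)=x$. From \cite[Sections~5.1 and~5.2]{Sze75} we recall that, for $j\ge1$,
\begin{equation}\label{rec}
j\ell_j=(x-2j+2)\ell_{j-1}-(j-2)\ell_{j-2},\qquad x\ell_j'=j\ell_j+(j-1)\ell_{j-1}.
\end{equation}
Moreover, $k!\,\ell_k(x)=\prod_{n=1}^k(x-x_n)$ with $x_n\ge0$ and $\sum x_n=k(k-1)$.

\begin{lemma}\label{l.hankel}
Let $x\in\CC\setminus\{0\}$. Then $-x^2/16\in\Zz$ if and only if $1$ or $-1$ is an eigenvalue of the matrix
\[
M(x)\coloneqq e^{-x/2}\big(\ell_{k-j-n}(x)\big)_{j,n=0}^k .
\]
In particular, every $z\in\Zz$ of sufficiently large modulus satisfies $|\arg z|\le\pi/4$.
\end{lemma}

\begin{proof}
With $\kappa\coloneqq x/4$, the operator in \eqref{interval} is $(\kappa+\partial_y)^m(\kappa-\partial_y)^m$. So $u$ is a solution if and only if $v\coloneqq(\kappa-\partial_y)^mu$ equals $e^{-\kappa y}p(y)$ for a polynomial $p$ of degree at most $k$. The operator $(\kappa-\partial_y)^m$ is injective on $H_0^m(-1,1)$, and its range consists of those $v\in L^2$ for which $e^{-\kappa y}v$ is orthogonal to all such polynomials. Substituting $\tau=2\kappa(y+1)$, we see that $-\kappa^2\in\Zz$ if and only if the bilinear form $\int_0^xe^{-\tau}p(\tau)\tilde p(\tau)\dx\tau$ is degenerate on the polynomials of degree at most $k$.

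We use the basis $p_j\coloneqq(-1)^jL_j^{(0)}$, which is orthonormal for the weight $e^{-\tau}$ on $(0,\infty)$. The addition formula for Laguerre polynomials reads $p_j(\tau+x)=\sum_n\ell_{j-n}(x)p_n(\tau)$. Writing $\int_0^x=\int_0^\infty-\int_x^{x+\infty}$, we find that the form has the matrix $I-TT^\top$ with $T\coloneqq e^{-x/2}(\ell_{j-n}(x))_{j,n}$. Reversing the order of the rows turns $T$ into the symmetric matrix $M(x)$. Hence $\det(I-TT^\top)=\det(I-M(x)^2)$.

The last assertion holds because $M(x)\to0$ as $x\to\infty$ with $|\arg x|\le3\pi/8$.
\end{proof}

\begin{proposition}\label{p.left}
If $m\ge4$, then $\Zz$ contains a point with negative real part.
\end{proposition}

\begin{proof}
We have to find $x$ with $|\arg x|<\pi/4$ such that $M(x)$ has the eigenvalue $1$ or $-1$. Put
\[
(\xi_1,\xi_2)\coloneqq
\begin{cases}
(9,\ 12.5)&\text{if }k=3,\\
(12,\ 16)&\text{if }k=4,\\
(3.5k-2,\ 3.5k+5.5)&\text{if }k\ge5,
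\end{cases}
\]
so that $\xi_1\ge3k$. We work in the convex set
\[
D\coloneqq\{x\in\CC:\re x\ge\im x,\ \re x+\im x\ge2\xi_1\},
\]
whose interior lies in the sector $|\arg x|<\pi/4$.\smallskip

\emph{Step 1: the leading entry of $M$.} For $x\in D$ and $1\le j\le k$ we have
\[
|x-2j+2|\ge\sqrt2\,(\xi_1-j+1)\ge3j+\tfrac13(j-2).
\]
It suffices to check the second inequality for $j=k$. Starting from $|\ell_1|\ge3$, induction in \eqref{rec} gives
\begin{equation}\label{third}
|\ell_j(x)|\ge3|\ell_{j-1}(x)|>0,\qquad x\in D,\ 1\le j\le k.
\end{equation}
As $[2\xi_1,\infty)\subseteq D$, it follows that $x_n<2\xi_1$. Therefore
\[
\psi(x)\coloneqq-\frac x2+\sum_{n=1}^k\log(x-x_n)-\log k!
\]
is holomorphic near $D$, and $e^\psi=e^{-x/2}\ell_k$. By \eqref{rec} and \eqref{third},
\begin{equation}\label{psiprime}
\Big|\psi'(x)+\frac12\Big|\le\frac{4k}{3|x|}\le\frac4{9\sqrt2}<\frac1{2\sqrt2},\qquad x\in D.
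\end{equation}

\emph{Step 2: $\re\psi(\xi+i\xi)>\frac14$ for $\xi_1\le\xi\le\xi_2$.} At $x=\xi+i\xi$, put $\omega_j\coloneqq e^{-i\pi/4}j\ell_j/\ell_{j-1}$. Then $\omega_1=\sqrt2\,\xi$, and \eqref{rec} becomes
\[
\omega_j=\sqrt2\,(\xi-j+1)+i\sqrt2\,(j-1)+(j-1)(j-2)\,\frac i{\omega_{j-1}} .
\]
The map $\omega\mapsto i/\omega$ preserves the closed first quadrant without the origin. By induction, $\omega_j$ lies in this quadrant and $\re\omega_j\ge\sqrt2\,(\xi-j+1)$. Hence
\[
|e^{\psi(\xi+i\xi)}|\ge b_k(\xi)\coloneqq2^{k/2}\binom\xi ke^{-\xi/2}.
\]
The function $b_k$ decreases for $\xi\ge3k$. The values $b_3(12.5)>1.37$, $b_4(16)>2.4$ and $b_5(23)>1.9$ all exceed $e^{1/4}<1.29$. For $k\ge5$ and $\xi=3.5k+5.5\le5k$, we have
\[
\frac{b_{k+1}(\xi+3.5)}{b_k(\xi)}\ge\sqrt2\,e^{-7/4}\,\frac{\xi+3.5}{k+1}\Big(1+\frac{2.5k}\xi\Big)\ge0.24\cdot3.5\cdot1.5>1 .
\]
This proves the claim for all $k\ge3$.\smallskip

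\emph{Step 3: the range of $\psi$.} We have
\[
\vartheta(\xi)\coloneqq\im\psi(\xi+i\xi)=-\frac\xi2+\frac{k\pi}4+\sum_{n=1}^k\arctan\frac{x_n}{2\xi-x_n}.
\]
We claim that $[\vartheta(\xi_2),\vartheta(\xi_1)]$ contains $[\pi l-\frac14,\pi l+\frac14]$ for some integer $l$. For $k\ge5$ this follows from $\vartheta(\xi_1)-\vartheta(\xi_2)\ge3.75>\pi+\frac12$. For $k=3,4$ the sum lies between $0$ and $k(k-1)/(2\xi-k(k-1))$. This gives $\vartheta(\xi_1)>-2.86$ and $\vartheta(\xi_2)<-3.5$, so we can take $l=-1$.

By \eqref{psiprime}, $|\arg(-\psi')|<\pi/4$ on $D$, and $|\psi'|$ is bounded from below. Since $D$ is convex, $\psi$ is injective on $D$. Moreover, a solution of $\dot x=-1/\psi'(x)$ that starts in $D$ exists for all positive times and stays in the interior of $D$. Along it, $\psi(x(\tau))=\psi(x(0))-\tau$. We start at the points $\xi+i\xi$ with $\xi_1\le\xi\le\xi_2$ and use Step~2. It follows that the image of the interior of $D$ contains the closed disc of radius $\frac14$ about $i\pi l$.\smallskip

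\emph{Step 4: conclusion.} For $|\omega|\le\frac14$ let $x\coloneqq\psi^{-1}(i\pi l-\omega)$. Then
\[
M(x)=(-1)^le^{-\omega}\begin{pmatrix}1&v^\top\\v&Q\end{pmatrix},
\]
where $v$ and $Q$ are holomorphic in $\omega$. By \eqref{third}, the entry $(j,n)$ of the block matrix has modulus at most $3^{-j-n}$, so $|v|^2\le\frac18$ and $\|Q\|\le\frac18$. The number $(-1)^l$ is an eigenvalue of $M(x)$ if
\[
e^\omega-1=v^\top(e^\omega-Q)^{-1}v .
\]
As $|e^\omega|>\frac34$, the right-hand side has modulus less than $\frac15$. For $|\omega|=\frac14$, the left-hand side has modulus at least $\frac32-e^{1/4}>\frac15$. By Rouch\'e's theorem, the equation has a solution.
\end{proof}

\section{Eigenvalue asymptotics on thin convex cones}\label{s.thin}

In this section $a>0$ and $\varphi_0\in(0,\frac\pi2)$ are fixed, the dimension $d$ tends to infinity, and $h\coloneqq2/(d-2)$. Constants do not depend on $d$. We write $x=(x_1,x_2,x'')$ and consider the convex cone
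\begin{equation}\label{cone}
K^h\coloneqq\{x\in\R^d:\ |x_2|<x_1\tan(ah),\ |x''|<x_1\tan\varphi_0\}.
\end{equation}
Let $\Sigma$ be its intersection with the unit sphere, and let $V$ be the space of those functions in $H_0^m(\Sigma)$ that are invariant under the orthogonal transformations of $x''$.

On $L^2(\mathbb S^{d-1})$ we put $H\coloneqq1-h^2\Delta_{\mathbb S}$ and $\fa_k(u,v)\coloneqq\la H^{k/2}u,H^{k/2}v\ra$. We use $\fa_m$ as the inner product of $V$. For a polynomial $Q(X)=\sum_{k\le m}q_kX^k$, let $[Q]$ be the bounded operator on $V$ with
\[
\fa_m([Q]u,v)=\sum_{k\le m}q_k\,\fa_k(u,v).
\]
Thus $[X^m]=I$, and $[X^k]$ is compact with $0\le[X^k]\le[X^{m-1}]\le I$ for $k<m$.

The formula
\[
Q_{h,\mu^2}(X)\coloneqq\prod_{j=0}^{m-1}\Big(X-\big(\mu+h(m-1-2j)\big)^2\Big)
\]
defines a polynomial $Q_{h,w}(X)$ in $X$ and $w$, because the product is even in $\mu$. In polar coordinates,
\[
-h^2\Delta\big(|x|^{\nu-1/h}v\big)=|x|^{\nu-1/h-2}(H-h^2\nu^2)v .
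\]
Applying this $m$ times, starting from $\nu=\sigma+m-1$, we see that
\begin{equation}\label{crit}
[Q_{h,\mu^2}]\text{ is not invertible}\quad\Longrightarrow\quad\pm\mu/h\text{ are exponents of }(-\Delta)^m\text{ in }K^h .
\end{equation}

We introduce coordinates on the sphere by $x_1+ix_2=e^{iahy}\cos\varphi$ and $|x''|=\sin\varphi$. Then
\[
\Sigma=\{|y|<1,\ \tan\varphi<\cos(ahy)\tan\varphi_0\}.
\]
We multiply invariant functions by a constant multiple of $(\cos\varphi\,\sin^{d-3}\varphi)^{1/2}$, so that the surface measure becomes $\mathrm d\varphi\dx y$. In this representation,
\begin{equation}\label{Hcoord}
H=-h^2\partial_\varphi^2-\frac{\partial_y^2}{a^2\cos^2\varphi}+\frac{(1-\frac h2)(1-\frac{3h}2)}{\sin^2\varphi}-\frac{h^2}{4\cos^2\varphi}.
\end{equation}
For small $h$, the sum of the last two terms is at least $\frac12\sin^{-2}\varphi$ on $(0,\varphi_0)$. We compare $H$ with the operators
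\[
H_{\varphi,\xi}\coloneqq\xi^2+\frac1{\sin^2\varphi}-\frac{\partial_y^2}{a^2\cos^2\varphi},\qquad\xi\in\R,\ 0<\varphi<\frac\pi2,
\]
on $L^2(\R)$. Replacing $H$ by $H_{\varphi,\xi}$ and $V$ by $H_0^m(-1,1)$, we obtain forms $\fa_k^{\varphi,\xi}$ and operators $[Q]_{\varphi,\xi}$.

We write $n(\kappa,A)$ for the number of eigenvalues of $A$ that exceed $\kappa$, and $\|A\|_2$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{l.bounds}
Let $k<m$ and let $h$ be small.
\begin{enumerate}[(i)]
\item We have $n(\kappa,[X^k])\le C/(h\kappa)$ for $\kappa>0$, and $\|[X^k]\|_2^2\le C/h$.
\item The $j$-th largest eigenvalue of $[X^k]_{\varphi,\xi}$ is at most $\big(\xi^2+\sin^{-2}\varphi+(\frac{\pi j}{2a})^2\big)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the spectral theorem, the sequence $\fa_k(u)\coloneqq\fa_k(u,u)$ is increasing and logarithmically convex in $k$. Hence
\begin{equation}\label{logconv}
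\frac{\fa_k(u)}{\fa_m(u)}\le\frac{\fa_{m-1}(u)}{\fa_m(u)}\le\frac{\fa_0(u)}{\fa_1(u)} .
\end{equation}
By \eqref{Hcoord} and the min-max principle, $n(\kappa,[X^k])$ is at most the number of Dirichlet eigenvalues of $-h^2\partial_\varphi^2-a^{-2}\partial_y^2$ on $(0,\varphi_0)\times(-1,1)$ below $1/\kappa$. This number is at most $C/(h\kappa)$. Since $\|[X^k]\|_2^2=\int_0^12\kappa\,n(\kappa,[X^k])\dx\kappa$, assertion (i) follows. Assertion (ii) follows in the same way from \eqref{logconv} for the forms $\fa_k^{\varphi,\xi}$.
\end{proof}

The next result is a Weyl law with an operator-valued symbol. We prove it by the usual localization method.

\begin{proposition}\label{p.weyl}
Let $w<0$ and $Q(X)\coloneqq(X-w)^m-X^m$. For all but countably many $\kappa>0$,
\[
\lim_{h\to0}h\,n(\kappa,[Q])=\Lambda(\kappa)\coloneqq\frac1{2\pi}\int_0^{\varphi_0}\!\!\int_\R n(\kappa,[Q]_{\varphi,\xi})\dx\xi\dx\varphi .
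\]
\end{proposition}

\begin{proof}
The \emph{index} of a form is the largest dimension of a subspace on which it is negative definite. Thus $n(\kappa,[Q])$ is the index of
\[
\fq_\kappa\coloneqq\kappa\,\fa_m-\sum_{k<m}\binom mk|w|^{m-k}\fa_k
\]
on $V$. Fix $\kappa$, and let $\delta>0$ be small. Below, $\kappa'$ ranges over $[\kappa/2,2\kappa]$, and each error is absorbed by changing $\kappa'$ by $\delta$. For an interval $I$, let $\Lambda_I$ be the integral in the statement with $I$ in place of $(0,\varphi_0)$. By Lemma~\ref{l.bounds}(ii), the integrand is bounded and vanishes for large $|\xi|$, so $\Lambda_I(\kappa')\le C|I|$. We collect four observations.\smallskip

(a) There is $\varphi_1>0$ such that $\fq_{\kappa'}(u)\ge0$ whenever $u$ is supported in $\{\varphi\le2\varphi_1\}$, and $\Lambda_{(0,2\varphi_1)}(\kappa')=0$. This follows from \eqref{Hcoord}, \eqref{logconv} and Lemma~\ref{l.bounds}(ii).\smallskip

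(b) Let $\chi_j(\varphi)$ be finitely many smooth real functions, independent of $h$ and constant near $0$, with $\sum\chi_j^2=1$ on $[0,\varphi_0]$. Then
\[
\Big|\fa_k(u)-\sum_j\fa_k(\chi_ju)\Big|\le C_\chi\,h\,\fa_m(u),\qquad u\in V,\ k\le m .
\]
To see this, let $u$ be a test function and use the variables $(\varphi/h,y)$. While $\varphi$ stays in a compact subset of $(0,\frac\pi2)$, the operator \eqref{Hcoord} is uniformly elliptic, and all derivatives of its coefficients are uniformly bounded. Interior estimates on unit squares, applied to $u$ extended by zero, bound the $H^m$-norm of $u$ over this region by $C\fa_m(u)^{1/2}$. The operator $\sum_j\chi_jH^k\chi_j-H^k$ has order less than $2k$. Its coefficients are supported in such a region and are $O(h)$ together with their derivatives. Integration by parts gives the estimate.

Consequently, for small $h$, the index of $\fq_{\kappa'}$ is at most the sum of the indices of $\fq_{\kappa'-\delta}$ on the functions supported in $\operatorname{supp}\chi_j$.\smallskip

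(c) Let $I\subseteq(\varphi_1,\varphi_0+\delta)$ be an interval with midpoint $\alpha$. On $I\times(-1,1)$ we replace $H$ by the constant-coefficient operator $-h^2\partial_\varphi^2+H_{\alpha,0}$. Let $n^D(\kappa',I)$ be the index of the resulting form on $H_0^m(I\times(-1,1))$. Let $n^P(\kappa',I)\ge n^D(\kappa',I)$ be its index when the Dirichlet conditions in $\varphi$ are replaced by periodic ones. On $H_0^m(I\times(-1,1))$, the replacement changes $\fa_k(u)$ by at most $C(|I|+h)\fa_m(u)$. So for small $|I|$ and $h$, the index of $\fq_{\kappa'}$ on this space lies between $n^D(\kappa'+\delta,I)$ and $n^D(\kappa'-\delta,I)$.\smallskip

(d) Expanding in Fourier series, we find
\[
n^P(\kappa',I)=\sum_{j\in\mathbb Z}n\big(\kappa',[Q]_{\alpha,2\pi hj/|I|}\big).
\]
The forms $\fa_k^{\varphi,\xi}$ depend continuously on $(\varphi,\xi)$, and only bounded $\xi$ contribute. For small $|I|$ and then small $h$, we therefore have
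\[
\Lambda_I(\kappa'+\delta)\le h\,n^P(\kappa',I)\le\Lambda_I(\kappa'-\delta).
\]
We also apply the argument of (b) to the periodic problem, with one cut-off function supported in the interior of $I$ and a second one supported in an arc of length $\delta|I|$ about the identified end points. The second piece is estimated by Fourier series on this arc. For small $h$ this gives
\[
h\,n^P(\kappa'+\delta,I)\le h\,n^D(\kappa',I)+C\delta|I| .
\]

For the upper bound, we cover $[0,\varphi_0]$ by $[0,2\varphi_1)$ and by short open intervals in $(\varphi_1,\varphi_0+\delta)$ whose mutual overlaps have total length at most $\delta$. We then apply (a)--(d) to a subordinate family $\chi_j$. For the lower bound, we divide $(\varphi_1,\varphi_0-\delta)$ into short intervals. For small $h$ the corresponding rectangles lie in $\Sigma$, and functions on different rectangles are orthogonal for $\fq_\kappa$. We then apply (a), (c) and (d). For small $h$, the two bounds read
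\[
\Lambda(\kappa+3\delta)-C\delta\le h\,n(\kappa,[Q])\le\Lambda(\kappa-3\delta)+C\delta ,
\]
where $C$ does not depend on $\delta$. This proves the assertion at every point of continuity of the monotone function $\Lambda$.
\end{proof}

\section{Unbounded polyharmonic functions}\label{s.poly}

We are now ready for the second main result.

\begin{theorem}\label{t.poly}
Let $m\ge4$. There are $\beta>0$ and $d_0$, depending only on $m$, with the following property. For every $d\ge d_0$ there are a bounded convex domain $\Omega\subseteq\R^d$ and a real $f\in C_c^\infty(\Omega)$ such that the solution $u\in H_0^m(\Omega)$ of $(-\Delta)^mu=f$ satisfies
\[
\Big(r^{-d}\int_{\Omega\cap B_r}|u|^2\dx x\Big)^{1/2}\ge c\,r^{-\beta d}
\]
for all small $r>0$. In particular, $u$ is unbounded.
\end{theorem}

The problem for the exponents is not self-adjoint, so approximate solutions built from Proposition~\ref{p.left} would not prove that an exponent exists. We use instead the principle of Yang and Lee \cite{YL52}, see also \cite{Sok04}: where a sequence of holomorphic functions has no zeros, the limit of their normalized logarithms has no singularities.

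We need the following facts on regularized determinants from \cite[Chapters~3 and~9]{Sim05}. The function $\dett(I+A)$ is holomorphic in the Hilbert--Schmidt operator $A$, vanishes exactly when $I+A$ is not invertible, and satisfies $|\dett(I+A)|\le\exp(\frac12\|A\|_2^2)$. For $\|A\|<1$,
\begin{equation}\label{series}
\log\dett(I+A)=-\sum_{n\ge2}\frac{\tr\,(-A)^n}n .
\end{equation}
If $A$ is of trace class, then $\dett(I+A)=\det(I+A)e^{-\tr A}$, where the Fredholm determinant is multiplicative and $|\det(I+A)|\le e^{\|A\|_1}$.

\begin{proof}[Proof of Theorem~{\rm\ref{t.poly}}]
\emph{Step 1: choice of the cone.} Consider the operators
\[
T(z)\coloneqq(-\partial_y^2-z)^m\colon H_0^m(-1,1)\to H^{-m}(-1,1).
\]
Then $T(0)^{-1}T(z)-I$ is a polynomial of degree $m$ in $z$. By the argument of Lemma~\ref{l.bounds}(ii), its coefficients are of trace class. So $\Theta(z)\coloneqq\det(T(0)^{-1}T(z))$ is an entire function of order at most $m$. Its zeros $z_j$, repeated according to multiplicity, are the points of $\Zz$. With $p\coloneqq m+1$, Hadamard's factorization theorem gives
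\begin{equation}\label{had}
(\log\Theta)^{(p)}(z)=-m!\sum_j(z_j-z)^{-p},\qquad\sum_j|z_j|^{1/2-p}<\infty .
\end{equation}

By Lemma~\ref{l.hankel} and Proposition~\ref{p.left}, there is a zero $z_*$ with smallest real part, and $\re z_*<0$. Hence $\re\sqrt{1+\eps z_*}<1$ for small $\eps>0$. We fix such an $\eps$, and then $\varphi_0$ close to $\frac\pi2$ and $\gamma<1$, so that
\[
w_*\coloneqq\sin^{-2}\varphi_0+\eps z_*\quad\text{satisfies}\quad\re w_*>0\ \text{ and }\ \re\sqrt{w_*}<\gamma .
\]
We use the cone \eqref{cone} with $a\coloneqq1/(\sqrt\eps\cos\varphi_0)$. The parabolic region
\[
\Pi\coloneqq\{\mu^2:|\re\mu|<\gamma\}=\{w:|w|+\re w<2\gamma^2\}
\]
is open and convex. It contains $0$ and all points $w_*-s$ with $s\ge0$.

We claim that for every large $d$ there is $w\in\Pi$ such that $[Q_{h,w}]$ is not invertible. Granting this, \eqref{crit} provides an exponent with $-\gamma d/2<\re\sigma\le0$. Proposition~\ref{p.green} for $\Omega\coloneqq K^h\cap B_1$ then gives $\|u\|_{L^2(B_r)}\ge cr^{m+\gamma d/2}$. For large $d$, this proves the theorem with $\beta\coloneqq(1-\gamma)/4$.

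To prove the claim, we assume that $[Q_{h,w}]$ is invertible for all $w\in\Pi$ along a sequence $h\to0$.\smallskip

\emph{Step 2: a normal family.} The polynomial $Q_{h,w}(X)-(X-w)^m$ has degree less than $m$ in $X$, and its coefficients are $O(h)$, locally uniformly in $w$. By our assumption,
\[
F_h(w)\coloneqq h\log\dett[Q_{h,w}]
\]
is holomorphic in $\Pi$. We take the branch that is given by \eqref{series} near $w=0$. Lemma~\ref{l.bounds}(i) shows that $F_h(0)\to0$, and that $\re F_h\le\frac h2\|[Q_{h,w}]-I\|_2^2$ is bounded above on compact sets, uniformly in $h$. By the Borel--Carath\'eodory inequality and Montel's theorem, a subsequence converges to a holomorphic function $F$ on $\Pi$.\smallskip

\emph{Step 3: the limit near $0$.} Let $w<0$ be close to $0$, and let $Q$ be as in Proposition~\ref{p.weyl}, so that $0\le[Q]\le C[X^{m-1}]$. Both $[Q]$ and $[Q_{h,w}]-I$ have operator norm at most $\frac12$ and Hilbert--Schmidt norm $O(h^{-1/2})$. Their difference has Hilbert--Schmidt norm $O(h^{1/2})$. By \eqref{series},
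\[
F_h(w)=h\log\dett(I+[Q])+O(h)=-\int_0^\infty\frac\kappa{1+\kappa}\,h\,n(\kappa,[Q])\dx\kappa+O(h).
\]
By Lemma~\ref{l.bounds}(i) the integrand is uniformly bounded, and it vanishes for $\kappa\ge\frac12$. Proposition~\ref{p.weyl} and Tonelli's theorem yield
\begin{equation}\label{limit}
F(w)=\frac1{2\pi}\int_0^{\varphi_0}\!\!\int_\R\log\dett[(X-w)^m]_{\varphi,\xi}\dx\xi\dx\varphi .
\end{equation}
By \eqref{series} and Lemma~\ref{l.bounds}(ii), the integrand is holomorphic in a fixed disc about $w=0$, with an integrable majorant. So \eqref{limit} holds in this disc and may be differentiated under the integral.

With $b_1\coloneqq\xi^2+\sin^{-2}\varphi$ and $b_2\coloneqq(a\cos\varphi)^{-2}$, we have
\[
[(X-w)^m]_{\varphi,\xi}=T\Big(-\frac{b_1}{b_2}\Big)^{-1}T\Big(\frac{w-b_1}{b_2}\Big).
\]
Thus the integrand in \eqref{limit} differs from $\log\Theta((w-b_1)/b_2)$ by a polynomial in $w$ of degree at most $m$. By \eqref{had}, we obtain $F^{(p)}=-\frac{m!}{2\pi}\sum_jG_j$ near $0$, where
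\[
G_j(w)\coloneqq\int_0^{\varphi_0}\!\!\int_\R\frac{\mathrm d\xi\dx\varphi}{(\xi^2+W_j(\varphi)-w)^p},\qquad
W_j(\varphi)\coloneqq\frac1{\sin^2\varphi}+\frac{z_j}{a^2\cos^2\varphi}.
\]
The interchange of sum and integral is justified by the estimate in the next step.\smallskip

\emph{Step 4: a singularity in $\Pi$.} By the choice of $z_*$, we have
\begin{equation}\label{realpart}
\re\big(W_j(\varphi)-w_*\big)\ge c\,(\varphi_0-\varphi)
\end{equation}
for all $j$ and $0<\varphi\le\varphi_0$. So every $G_j$ is holomorphic for $\re w<\re w_*$. All but finitely many $z_j$ satisfy $|\arg z_j|\le\pi/4$. For these and $\re w\le\re w_*$ we have $\re(W_j(\varphi)-w)\ge c|z_j|$, hence $|G_j(w)|\le C|z_j|^{1/2-p}$. By \eqref{had}, their sum converges uniformly and is bounded. The identity $F^{(p)}=-\frac{m!}{2\pi}\sum_jG_j$ therefore holds on the whole convex set $\Pi\cap\{\re w<\re w_*\}$.

Now let $w=w_*-s$ with $s\downarrow0$, and consider the finitely many remaining terms. If $z_j\ne z_*$, then $W_j(\varphi_0)\ne w_*$. Together with \eqref{realpart}, this gives $|\xi^2+W_j(\varphi)-w|\ge c(1+\xi^2)$, so $G_j(w)$ remains bounded.

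If $z_j=z_*$, then $W_j(\varphi_0)=w_*$, and $\alpha\coloneqq-W_j'(\varphi_0)$ has positive real part. Put $C_p\coloneqq\int_\R(1+\xi^2)^{-p}\dx\xi$. Integrating in $\xi$ gives
\[
G_j(w_*-s)=C_p\int_0^{\varphi_0}\big(W_j(\varphi)-w_*+s\big)^{1/2-p}\dx\varphi .
\]
We substitute $\varphi=\varphi_0-s\tau$. By \eqref{realpart} and dominated convergence,
\[
s^{p-3/2}\,G_j(w_*-s)\to C_p\int_0^\infty(1+\alpha\tau)^{1/2-p}\dx\tau=\frac{C_p}{(p-\frac32)\,\alpha}\ne0 .
\]
The terms with $z_j=z_*$ are all equal, so $|F^{(p)}(w_*-s)|\to\infty$. But $F$ is holomorphic at $w_*\in\Pi$. This contradiction proves the claim.
\end{proof}

\begin{remark}\label{r.open}
The assumption $m\ge4$ enters only through Proposition~\ref{p.left}. For $m=1$ and $m=2$ the conclusion of Theorem~\ref{t.poly} is false, by the barrier argument and by \cite{MM08}. We do not know whether solutions for $(-\Delta)^3$ have bounded third derivatives on all convex domains. As the proof uses compactness, it gives no value for $d_0$.
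\end{remark}

\end{document}
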